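# An isolated one-particle band for every convex potential – Application to quantum anharmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper proves that the bottom of the spectrum of a Schrödinger operator with a convex potential on $\mathbb R^n$ has a one-particle structure, with constants that depend neither on $n$ nor on the potential. At most $n$ excited states have an excitation energy below $1.003$ times the fundamental gap. Every state below $1.001$ times the gap has oscillator strength at least $1/500$. No smallness, symmetry, smoothness or correlation inequality is assumed, and Dirichlet problems on convex domains are included. The proof rests on a new lower bound for the curvature of the ground state. As an application, the infinite-volume two-point function of a pinned convex quantum anharmonic crystal is shown to have an isolated mass shell at every coupling strength.

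**Index Terms.** Anharmonic crystals, Bochner formula, convex potentials, one-particle states, upper mass gap.

## I. INTRODUCTION

Vibrating membranes, quantum crystals and lattice boson fields are all described by a Hamiltonian
$$\mathcal H=-\Delta+W(x),\qquad x\in\mathbb R^n,\tag{1}$$
where $n$ is often very large. When $W$ is quadratic, the lowest excited states are products of a linear function with the ground state, and two quanta cost at least twice the fundamental gap. The particle interpretation of an interacting model requires that two features of this picture survive as $n\to\infty$. The lowest excitations must overlap the states created by linear observables, and an *upper gap* must separate them from the rest of the spectrum [1].

These properties are classically obtained by expansions at weak coupling [2], [3]. They are also known for particular models with additional structure, such as the Ising model above its critical temperature [4] and, recently, the planar $O(3)$ field [5]. For convex potentials, Sjöstrand [6] and Matte and Møller [7] obtained results that are uniform in $n$, but only in the semiclassical limit.

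Convexity has also long been used non-perturbatively. It makes the ground state log-concave [8] and bounds the fundamental gap from below [9], [10]. Lin [11] proved that the second Dirichlet eigenvalue of a convex planar domain is at most double. Chen, Long and Zhang [12] recently obtained the bound $n$ in $\mathbb R^n$, using an argument of Klartag [13] and Barthe and Klartag [14]. They separate the first $n$ excited states from higher ones at the scale $(\operatorname{diam})^{-2}$, which disappears in the thermodynamic limit. The recent proof of the Kannan–Lovász–Simonovits (KLS) conjecture [15] determines the fundamental gap up to a universal factor, but does not separate it from the next levels. To our knowledge, it has remained open whether convexity alone produces an isolated one-particle band, uniformly in $n$.

This paper answers that question affirmatively. Log-concavity of the ground state is not enough for this purpose, as an elementary example will show. The proof uses the convexity of $W$ a second time, through a third-order Bochner inequality that is iterated along the ground-state semigroup.

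Section II states the main results, and Section III presents the tools behind them. Section IV treats anharmonic crystals. Section V compares the bounds with exactly solvable cases, and Section VI concludes. The theorems are proved in the appendices.

## II. MODEL

This section defines the class of Hamiltonians, states the band theorem, and introduces the functional inequality from which it follows. The main notation is collected in Table I.

**TABLE I.** Notation.

| Symbol | Meaning |
|---|---|
| $E_k,\ \psi_k$ | eigenvalues and eigenfunctions of $\mathcal H$, $k\ge0$ |
| $\gamma_k$ | excitation energy $E_k-E_0$ |
| $D$ | dipole map |
| $\mu,\ H$ | ground-state measure and Hessian of its potential |
| $A,\ P_t$ | ground-state generator and semigroup |
| $\mathcal V,\ \mathcal E,\ \mathcal C$ | variance, energy and curvature forms |

### A. Convex Hamiltonians

**Assumption 1.** The potential $W:\mathbb R^n\to(-\infty,+\infty]$ is convex, lower semicontinuous and finite on a nonempty open set, and $W(x)\to\infty$ as $|x|\to\infty$.

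The operator (1) is defined by the closed form $Q(\psi)=\int|\nabla\psi|^2+W\psi^2$ on the functions $\psi\in H^1(\mathbb R^n)$ with $\int|W|\psi^2<\infty$. Setting $W=+\infty$ outside a convex body gives the Dirichlet problem. The spectrum is discrete, $E_0<E_1\le E_2\le\cdots$, with real orthonormal eigenfunctions $\psi_k$ and $\psi_0\ge0$.

For $s\ge1$, let $\mathcal B_s$ be the span of the $\psi_k$ with $k\ge1$ and $\gamma_k\le s\gamma_1$. The *dipole map* is the linear map defined by
$$D\psi_k=\sqrt{\gamma_k}\int x\,\psi_0\psi_k\,dx\in\mathbb R^n,\qquad k\ge1 .$$
The number $|D\psi_k|^2$ is the oscillator strength of $\psi_k$. It equals $1$ for the lowest excited states of a harmonic oscillator.

**Theorem 1.** *Under Assumption 1, the following statements hold.*

*(i) For every $s\ge1$ and $\psi\in\mathcal B_s$,*
$$z(s)\|\psi\|^2\le|D\psi|^2\le\|\psi\|^2,\qquad z(s)=1-s+\frac1{320s^2}.\tag{2}$$

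*(ii) For every $k\ge1$,*
$$\gamma_{nk+1}-\gamma_k\ge\frac{\gamma_1^3}{320\,\gamma_{nk+1}^2}.\tag{3}$$

*Proof:* See Appendix B. ∎

One has $z(1)=1/320$, $z(1.001)>1/500$ and $z(1.003)>0$. Hence $D$ is injective on $\mathcal B_{1.003}$, and
$$E_{n+1}-E_0>1.003\,(E_1-E_0).$$

The map $D$ also respects symmetries. If $R$ is orthogonal and $W\circ R=W$, then $D(\psi\circ R^{-1})=RD\psi$. Thus, when $W$ is even, every state in $\mathcal B_{1.003}$ is odd. When the symmetries of $W$ act irreducibly on $\mathbb R^n$, one has $E_1=\dots=E_n$ and $E_{n+1}-E_n>0.003\,\gamma_1$.

The closest earlier results are the following. The injectivity of $D$ on the first eigenspace, without any lower bound, is [14, Lemma 14] for smooth strictly log-concave measures. For the Dirichlet Laplacian on a bounded convex domain $\Omega$, [12, Theorem 1.3] gives
$$\gamma_{nk+1}-\gamma_k\ge 2\pi^2/(\operatorname{diam}\Omega)^2.\tag{4}$$
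The dimension count behind (3) is the one used there. The new point is that the separation is measured by the spectrum itself rather than by the diameter.

### B. Ground-state curvature

Theorem 1 is first proved for regular potentials, with constants independent of the regularity parameters.

**Assumption 2.** The potential $W$ is smooth, and $\frac12\alpha^2I\preceq\nabla^2W\preceq\frac12\beta^2I$ for some $0<\alpha\le\beta$.

Write $\psi_0^2=e^{-V}$, $\mu=e^{-V}dx$ and $H=\nabla^2V$. Division by $\psi_0$ transforms $\mathcal H-E_0$ into
$$A=-\Delta+\nabla V\cdot\nabla\quad\text{on }L^2(\mu),$$
whose eigenvalues are the $\gamma_k$. Let $P_t=e^{-tA}$. For $g$ in the form domain $H^1(\mu)$, set
$$\mathcal V(g)=\operatorname{Var}_\mu(g),\qquad\mathcal E(g)=\int|\nabla g|^2d\mu,\qquad\mathcal C(g)=\int\nabla g\cdot H\nabla g\,d\mu .$$
For functions with values in a separable Hilbert space, $A$ acts componentwise and these forms are summed over an orthonormal basis.

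**Theorem 2.** *Under Assumption 2, every $g\in H^1(\mu)$ satisfies*
$$\gamma_1^3\,\mathcal V(g)^2\le320\,\mathcal E(g)\,\mathcal C(g).\tag{5}$$

*Proof:* See Appendix A. ∎

The matrix $H$ may be arbitrarily small in some regions of space. Inequality (5) says that a function of low energy cannot hide its gradient there.

## III. METHOD

This section derives the relations used to prove Theorem 2. Assumption 2 is in force. Norms and inner products of functions are those of $L^2(\mu)$.

### A. A third-order Bochner inequality

The first lemma collects standard facts. The twice differentiated eigenvalue equation (6) is classical in the study of log-concavity.

**Lemma 1.** *The function $V$ is smooth, $\alpha I\preceq H\preceq2\beta I$, and*
$$H^2+AH=2\nabla^2W,\tag{6}$$
*where $A$ acts entrywise. Moreover, $C_c^\infty$ is a core for $A$, and $\nabla P_tg=e^{-t(A+H)}\nabla g$ for $g\in H^1(\mu)$.*

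*Proof:* See Appendix D. ∎

In particular, finite combinations $g$ of eigenfunctions satisfy the Bochner identity
$$\|Ag\|^2=\mathcal E(\nabla g)+\mathcal C(g).\tag{7}$$
The sign of the right-hand side of (6) gives a further inequality, one order higher.

**Lemma 2.** *Every vector field $u\in\operatorname{Dom}(A)^n$ satisfies*
$$2\langle Hu,(A+H)u\rangle\ge\|Hu\|^2+2\sum_k\langle\partial_ku,H\partial_ku\rangle.\tag{8}$$

*Proof:* For $u\in C_c^\infty$, two integrations by parts give
$$\begin{aligned}\langle Hu,Au\rangle&=\sum_k\langle\partial_ku,H\partial_ku\rangle+\frac12\sum_{i,j}\int\nabla H_{ij}\cdot\nabla(u_iu_j)\,d\mu\\&=\sum_k\langle\partial_ku,H\partial_ku\rangle+\frac12\langle u,(AH)u\rangle .\end{aligned}$$
By (6), the left-hand side of (8) exceeds the right-hand side by $2\langle u,(\nabla^2W)u\rangle\ge0$. Since $H$ is bounded, both sides of (8) are continuous in the graph norm of $A$. The inequality therefore extends to the domain. ∎

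### B. Iterated gradients

Let $g$ take values in a Hilbert space $\mathcal K$. Define
$$Sg=\big(\sqrt2\,\nabla P_tg\big)_{t>0},\qquad b_g(t)=\int\nabla P_tg\,d\mu .$$
The function $Sg$ takes values in the larger space $L^2(\mathbb R_+;\mathbb R^n\otimes\mathcal K)$, so $S$ can be iterated. Expansions of the variance in iterated gradients go back at least to [16]. Iterated centered gradients also drive the Song–Zhang criterion in the proof of the KLS conjecture [15, Section 3]. The new ingredient here is the monotonicity (11).

**Lemma 3.** *If $g\in H^1(\mu;\mathcal K)$, then $Sg$ is again of class $H^1(\mu)$, and*
$$\mathcal V(g)=\mathcal V(Sg)+2\int_0^\infty|b_g|^2dt,\tag{9}$$
$$\mathcal E(g)=\mathcal E(Sg)+2\int_0^\infty\mathcal C(P_tg)\,dt,\tag{10}$$
$$\mathcal C(g)\ge\mathcal C(Sg)+\int_0^\infty|\dot b_g|^2dt.\tag{11}$$
*In addition, for every $T\ge0$,*
$$2\int_T^\infty|b_g|^2dt\le e^{-2\gamma_1T}\mathcal V(g).\tag{12}$$

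*Proof:* By summation over components, it suffices to treat scalar $g$. Put $u_t=\nabla P_tg$. For $t>0$, Lemma 1 gives $u_t\in\operatorname{Dom}(A)^n$ and $\dot u_t=-(A+H)u_t$.

First, $\mathcal V(P_Tg)=2\int_T^\infty\|u_t\|^2dt$ and $\|u_t\|^2=\mathcal V(u_t)+|b_g(t)|^2$. This yields (9) and (12).

Next, $\frac d{dt}\|u_t\|^2=-2\mathcal E(u_t)-2\mathcal C(P_tg)$, which integrates to (10).

Finally, $\partial_ku_t=\nabla\partial_kP_tg$, so the sum in (8) equals $\mathcal C(u_t)$. Hence
$$\frac d{dt}\mathcal C(P_tg)=-2\langle Hu_t,(A+H)u_t\rangle\le-\|Hu_t\|^2-2\mathcal C(u_t).$$
Since $\int Au_t\,d\mu=0$, one has $\dot b_g=-\int Hu_t\,d\mu$, and so $|\dot b_g|\le\|Hu_t\|$. Integration in $t$ gives (11). ∎

These relations combine as follows. By (9), each application of $S$ moves part of the variance into the function $b_g$. By (12), this function has to decay in time, and by (11) its decay is paid for by the initial curvature. Relation (10) limits the number of steps needed to move half of the variance. That number depends on the unknown best constant in (5), but it enters the final estimate only through a logarithm. The best constant therefore satisfies a closed inequality in which $n$ does not appear.

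## IV. APPLICATION TO QUANTUM ANHARMONIC CRYSTALS

In this section, the coordinates of $x$ are indexed by the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, so that $n=L^d$. The finite-volume statement is given first, and the thermodynamic limit is then taken.

### A. Finite volume

Let $W$ satisfy Assumption 1 and be invariant under lattice translations. Write $m_L=\gamma_1$. The connected two-point function in imaginary time is
$$G_L(t,y)=\langle x_0\psi_0,e^{-t(\mathcal H-E_0)}x_y\psi_0\rangle-\langle\psi_0,x_0\psi_0\rangle^2,\qquad t>0,\ y\in\mathbb T_L .$$
Extend $D$ complex-linearly, which preserves (2), and choose complex eigenfunctions of definite momentum. The map $D$ commutes with translations. It therefore sends the states of momentum $p$ into the line spanned by the corresponding plane wave in $\mathbb C^{\mathbb T_L}$. The spatial Fourier transform of $G_L$ is then
$$\widehat G_L(t,p)=\int\frac{e^{-\omega t}}{\omega}\,\rho_{L,p}(d\omega),\qquad\rho_{L,p}=\sum_{k\ge1:\ \psi_k\text{ has momentum }p}|D\psi_k|^2\,\delta_{\gamma_k}.\tag{13}$$
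Since $D$ is a contraction, $\rho_{L,p}$ has mass at most $1$.

**Corollary 1.** *Each momentum sector contains at most one state with excitation energy in $[m_L,1.003\,m_L]$. If this energy is at most $1.001\,m_L$, the corresponding atom of $\rho_{L,p}$ has mass at least $1/500$.*

*Proof:* On the part of $\mathcal B_{1.003}$ with momentum $p$, the map $D$ is injective and takes values in a line. The bound on the mass is (2). ∎

### B. Infinite volume

The thermodynamic limit is taken for pinned crystals with finite-range interactions.

**Assumption 3.** For a finite set $B\subset\mathbb Z^d$ and all large $L$,
$$W(x)=\sum_{y\in\mathbb T_L}\Big[U(x_y)+\Phi\big((x_{y+c})_{c\in B}\big)\Big].$$
Here $\Phi$ is smooth with $0\preceq\nabla^2\Phi\preceq\Lambda I$. The function $U:\mathbb R\to(-\infty,+\infty]$ is lower semicontinuous and finite on an open interval, and $U(\xi)-k_0\xi^2$ is convex for some $k_0>0$.

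The ratio $\Lambda/k_0$ is arbitrary. The interaction need not be even or ferromagnetic, and $U$ may contain hard walls.

**Theorem 3.** *Under Assumption 3, every sequence $L\to\infty$ has a subsequence along which $m_L\to m\in(0,\infty)$ and $G_L\to G$ pointwise. For any such limit,*
$$\widehat G(t,p)=\int\omega^{-1}e^{-\omega t}\rho_p(d\omega),$$
*where $\rho_p$ is a measure on $[m,\infty)$ of mass at most $1$.*

*The set $O$ of momenta with $\rho_p([m,1.001\,m))>0$ is open and nonempty. There are continuous functions $\omega$ and $Z$ on $O$, with $\min\omega=m$ and $Z\ge1/500$, such that $\rho_p$ coincides with $Z(p)\delta_{\omega(p)}$ on $[m,1.003\,m)$. In particular, for $p\in O$ and $t>0$,*
$$0\le\widehat G(t,p)-\frac{Z(p)}{\omega(p)}e^{-\omega(p)t}\le\frac1m\,e^{-1.003\,mt}.$$

*Proof:* See Appendix C. ∎

The two-point function thus has an isolated one-particle shell near the bottom of its spectrum. The relative upper gap and the residue are bounded below by universal constants.

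## V. EXAMPLES

This section uses explicit spectra to assess the constants and the hypothesis of Theorem 1.

### A. Size of the constants

Table II lists four solvable models. The last two rows are computed from Airy functions.

**TABLE II.** Band separation and oscillator strength.

| Model | $\gamma_{n+1}/\gamma_1$ | $\lvert D\psi_1\rvert^2$ |
|---|---|---|
| Isotropic harmonic oscillator | $2$ | $1$ |
| Dirichlet cube, $n\ge2$ | $2$ | $256/(27\pi^2)\approx0.96$ |
| $W(x)=x$ on $(0,\infty)$ | $\approx1.82$ | $\approx0.75$ |
| $W(x)=\lvert x\rvert$ on $\mathbb R$ | $\approx1.69$ | not computed |

The best universal ratio therefore lies between $1.003$ and about $1.69$. In particular, the harmonic value $2$ is not valid in general.

For the cube $[0,\pi]^n$, the true value of $\gamma_{n+1}-\gamma_1$ is $3$. The bound (4) gives $2/n$, whereas Theorem 1 gives $0.009$ for every $n$. Thus (4) is numerically better in moderate dimension, but only Theorem 1 has the correct order.

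### B. Role of the convexity of $W$

Consider the log-concave measure proportional to $e^{-x}$ on $[0,R]$. Its Neumann generator has nonzero eigenvalues $\frac14+\pi^2k^2/R^2$ for $k\ge1$. The ratio of the first two tends to $1$ as $R\to\infty$. Hence Theorem 1 has no analogue for general log-concave measures, even in dimension one. It cannot be deduced from results that use only log-concavity, such as [14] or [15].

## VI. CONCLUSION

This paper showed that convexity of the potential alone forces an isolated band of at most $n$ states at the bottom of the excitation spectrum, with universal bounds on its separation and on its oscillator strengths. For pinned convex crystals, this yields an isolated mass shell of the two-point function without any restriction on the coupling.

The constants are not optimal, and the result describes only the part of the dispersion curve near its minimum. Finding the sharp ratio is left for future work, as is the extension to transfer matrices in discrete time.

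## APPENDIX A: PROOF OF THEOREM 2

Inequality (5) is invariant under the rescaling $W(x)\mapsto\ell^2W(\ell x)$, so assume $\gamma_1=1$. Define
$$\kappa=\inf_g\frac{\mathcal E(g)\,\mathcal C(g)}{\mathcal V(g)^2},$$
where the infimum runs over nonconstant scalar $g\in H^1(\mu)$. Since $\mathcal C\ge\alpha\mathcal E$ and $\mathcal E\ge\mathcal V$, one has $\kappa\ge\alpha>0$. By the Cauchy–Schwarz inequality over components,
$$\kappa\,\mathcal V(g)^2\le\mathcal E(g)\,\mathcal C(g)\tag{14}$$
also holds for Hilbert-valued $g$. Suppose, for a contradiction, that $\kappa<1/320$.

Fix a scalar $g$ with $\mathcal V(g)=1$, and put $r=\mathcal E(g)\ge1$. Let $g_j=S^jg$ and $v_j=\mathcal V(g_j)$. By (9) and (10), the sequence $(v_j)$ is nonincreasing and $\mathcal E(g_j)\le r$.

*1) Number of steps.* When $v_j>0$, put $r_j=\mathcal E(g_j)/v_j$. By the spectral theorem, $t\mapsto\mathcal V(P_tg_j)$ is log-convex, with logarithmic derivative $-2\mathcal E(P_tg_j)/\mathcal V(P_tg_j)$. Therefore
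$$\frac{\mathcal E(P_tg_j)}{\mathcal V(P_tg_j)}\le r_j,\qquad\mathcal V(P_tg_j)\ge v_je^{-2r_jt}.$$
Applying (14) to $P_tg_j$ gives
$$2\int_0^\infty\mathcal C(P_tg_j)\,dt\ge\frac{\kappa v_j}{r_j^2}\ge\frac{\kappa v_j^3}{r^2}.$$
Summing (10) over $j$ yields $\sum_jv_j^3\le r^3/\kappa$. There is thus a first index $N\ge1$ with $v_N\le1/2$, and
$$\sum_{j<N}v_j\le4\sum_{j<N}v_j^3\le\frac{4r^3}{\kappa}.\tag{15}$$

*2) Cost of the decay.* Let $b=(b_{g_0},\dots,b_{g_{N-1}})$, viewed as a function of $t$ with values in the orthogonal sum of the corresponding spaces. Summing (9) and (11) gives
$$\sigma:=2\int_0^\infty|b|^2dt=1-v_N\ge\frac12,\qquad\int_0^\infty|\dot b|^2dt\le\mathcal C(g).$$
Let $\tau$ be a random variable with density $2|b|^2/\sigma$. By (12) and (15),
$$\mathbb P(\tau>T)\le Re^{-2T},\qquad R=8r^3/\kappa\ge1 .$$
Hence $2\tau$ is stochastically dominated by $\log R$ plus a standard exponential variable, and
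$$\mathbb E(2\tau)^2\le(1+\log R)^2+1 .$$
Integration by parts gives $\int|b|^2dt=-2\int t\,\langle b,\dot b\rangle\,dt$. By the Cauchy–Schwarz inequality,
$$\Big(\frac\sigma2\Big)^2\le4\int_0^\infty t^2|b|^2dt\int_0^\infty|\dot b|^2dt\le\frac\sigma2\,\mathbb E(2\tau)^2\,\mathcal C(g).$$
It follows that
$$\mathcal C(g)\ge\frac1{4\big[(1+\log R)^2+1\big]}.\tag{16}$$

*3) Closing the inequality.* Put $w=1+\log(8/\kappa)$, so that $w>w_0:=1+\log2560>6$. The function
$$r\longmapsto\frac r{(w+3\log r)^2+1}$$
is increasing on $[1,\infty)$, because $\xi^2+1>6\xi$ for $\xi>6$. Thus (16) implies $\mathcal E(g)\mathcal C(g)\ge1/[4(w^2+1)]$. Taking the infimum over $g$ and using $\kappa=8e^{1-w}$ gives
$$e^{w-1}\le32(w^2+1).$$
However, $w_0<8.85$, so $e^{w_0-1}=2560>32(w_0^2+1)$. Since $e^w/(w^2+1)$ is increasing and $w>w_0$, this is a contradiction. Hence $\kappa\ge1/320$. ∎

## APPENDIX B: PROOF OF THEOREM 1

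### A. Regular potentials

Let Assumption 2 hold, and put $f_k=\psi_k/\psi_0$. To a finite sum $\psi=\sum_{k\ge1}c_k\psi_k$, associate $g=\sum_kc_k\gamma_k^{-1/2}f_k$. Then
$$\mathcal E(g)=\|\psi\|^2,\qquad\int\nabla g\,d\mu=\int x\,Ag\,d\mu=D\psi .$$
Jensen's inequality gives the upper bound in (2).

Suppose that only indices with $\gamma_k\le E$ occur in $\psi$. Then $\|Ag\|^2\le E\,\mathcal E(g)$ and $\mathcal V(g)\ge\mathcal E(g)/E$. Combining (5) and (7) gives
$$\mathcal E(\nabla g)\le\Big(E-\frac{\gamma_1^3}{320E^2}\Big)\|\nabla g\|^2.\tag{17}$$

For (i), take $E=s\gamma_1$. The Poincaré inequality applied to the components of $\nabla g$ reads
$$\mathcal E(\nabla g)\ge\gamma_1\big(\|\psi\|^2-|D\psi|^2\big).$$
Together with (17), this is the lower bound in (2).

For (ii), take $E=\gamma_{nk+1}$. The span of $f_1,\dots,f_{nk+1}$ contains a nonzero $g$ satisfying the $nk$ linear conditions $\langle\partial_ig,f_l\rangle=0$, for $1\le i\le n$ and $0\le l<k$. For this function, $\mathcal E(\nabla g)\ge\gamma_k\|\nabla g\|^2>0$. Then (17) gives (3).

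### B. General potentials

**Lemma 4.** *Let $W$ satisfy Assumption 1. Let $M_j$ be continuous functions increasing pointwise to $W$, with $M_1\ge c|x|-C$ for some $c>0$. Let each $W_j$ satisfy Assumption 2 and*
$$M_j\le W_j\le W+\varepsilon_j(1+|x|^2),\qquad\varepsilon_j\to0 .$$
*Then $E_k^{(j)}\to E_k$ for every $k$. Along a subsequence, the $\psi_k^{(j)}$ converge in $L^2(dx)$ to an orthonormal eigenbasis $(\psi_k)$ of $\mathcal H$, and $x\psi_0^{(j)}\to x\psi_0$ weakly in $L^2(dx)$.*

*Proof:* Compactly supported functions are dense in the domain of $Q$. The min–max principle therefore gives $\limsup_jE_k^{(j)}\le E_k$.

Consequently, for each $k$, the functions $\psi_k^{(j)}$ are bounded in $H^1(\mathbb R^n)$ and the integrals $\int|x|\,|\psi_k^{(j)}|^2$ are bounded. By Rellich's theorem and diagonal extraction, they converge in $L^2$ to orthonormal functions $\psi_k$.

Let $\psi^{(j)}\to\psi$ be a fixed finite combination of these functions. Apply weak lower semicontinuity and Fatou's lemma with a fixed $M_i$, and then let $i\to\infty$. This gives $Q(\psi)\le\liminf_jQ_j(\psi^{(j)})$. By min–max, $E_k\le\liminf_jE_k^{(j)}$. The argument applies to every subsequence, so the eigenvalues converge. Moreover $Q(\psi_k)\le E_k$, and induction on $k$ shows that $\psi_k$ is an eigenfunction for $E_k$.

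Finally, under $|\psi_0^{(j)}|^2dx$, each coordinate has bounded mean and variance at most $1/\gamma_1^{(j)}$. Since $\gamma_1^{(j)}\to\gamma_1>0$, the functions $x\psi_0^{(j)}$ are bounded in $L^2$. Their weak limit is necessarily $x\psi_0$. ∎

Now let $W$ satisfy Assumption 1, so that $W\ge c|x|-C$ for some $c>0$. Its Moreau envelopes
$$M_j(x)=\inf_{x'}\{W(x')+j|x-x'|^2\}$$
are convex, have $2j$-Lipschitz gradients, increase to $W$, and obey a lower bound of the same form. Let $\eta_j$ be a smooth even probability density supported in the ball of radius $1/j$. Then $M_j\le M_j*\eta_j\le M_j+1/j$. Lemma 4 thus applies to $W_j=M_j*\eta_j+|x|^2/j$.

The excitation energies and the vectors $D\psi_k$ converge, so (3) passes to the limit. For (2), let $K$ be the largest index with $\gamma_K\le s\gamma_1$. Apply the regular case with $s_j=\gamma_K^{(j)}/\gamma_1^{(j)}$, and use that $z$ is continuous and decreasing. ∎

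## APPENDIX C: PROOF OF THEOREM 3

### A. Bounds on the gap

Regularize the convex function $U(\xi)-k_0\xi^2$ by mollified Moreau envelopes. The resulting potentials satisfy Assumption 2 with $\alpha=2\sqrt{k_0}$, and Lemma 4 applies to them. By Lemma 1 and (7), their gaps are at least $\alpha$. Hence $m_L\ge2\sqrt{k_0}$.

A compactly supported product trial state gives $E_0\le CL^d$, while $\inf W\ge-CL^d$. By translation invariance, $\|\partial_{x_0}\psi_0\|^2\le2C$. The uncertainty principle then shows that the variance of $x_0$ is at least $1/(8C)$. Since $D$ is a contraction, this variance is at most $1/m_L$. Hence $m_L\le8C$, where $C$ does not depend on $L$.

### B. Spatial decay

The next step is to show that
$$|G_L(t,y)|\le c_1e^{-\theta\operatorname{dist}(0,y)},\tag{18}$$
with $c_1,\theta>0$ depending only on $k_0$, $\Lambda$ and $B$. The argument combines the covariance formula of Helffer and Sjöstrand [17] with Combes–Thomas weights [18].

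One may assume that $W$ is regular. Indeed, by Lemma 4, the eigenfunction expansion of $G_L(t,y)$ converges term by term under the above regularization. Its tail beyond the index $K$ is at most $e^{-\gamma_Kt}/\gamma_1$.

Fix $t>0$ and integers $q,\ell\ge1$ with $\ell t\ge1$. Put $\tau=t/q$ and $M=\ell q$. On arrays $(x^r)_{-M\le r\le M+q}$, let $\nu$ be the probability measure proportional to $e^{-\mathcal S}$, where
$$\mathcal S=|x^{-M}|^2+|x^{M+q}|^2+\sum_r\frac{|x^{r+1}-x^r|^2}{4\tau}+\tau\sum_rW(x^r).$$
Let $F$ be smooth and bounded, with $|F'|\le1$, and let $A_\nu\ge0$ be the generator of $\nu$. The covariance formula [17] states that
$$\operatorname{Cov}_\nu\big(F(x_0^0),F(x_y^q)\big)=\int w_{q,y}\,F'(x_y^q)\,d\nu,\qquad(A_\nu+\nabla^2\mathcal S)w=\nabla\big(F(x_0^0)\big).$$

Let $\Theta$ multiply the components at site $y$ by $e^{\theta\operatorname{dist}(0,y)}$. It commutes with every term of $A_\nu+\nabla^2\mathcal S$ except those coming from $\Phi$. Conjugation by $\Theta$, followed by symmetrization, changes $\nabla^2W$ by at most
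$$|B|^2\Lambda\big(\cosh(\theta\operatorname{diam}B)-1\big)$$
in operator norm. Choose $\theta$ so that this quantity is at most $k_0$. Put $\tilde w=\Theta w$ and test the equation for $w$ against $\Theta^2w$. Since $\nabla^2W\succeq2k_0I$, this gives
$$\mathcal N:=\sum_{r,y}\Big[\frac1{2\tau}\|\tilde w_{r+1,y}-\tilde w_{r,y}\|^2+\tau k_0\|\tilde w_{r,y}\|^2\Big]\le\|\tilde w_{0,0}\|,$$
with norms in $L^2(\nu)$.

Every real sequence $(a_r)$ with at least $1/\tau$ terms satisfies
$$\max_ra_r^2\le2\tau\sum_ra_r^2+\frac1\tau\sum_r(a_{r+1}-a_r)^2 .$$
Thus $\|\tilde w_{r,y}\|^2\le c_1\mathcal N$ for all $r$ and $y$, with $c_1=2\max(1,1/k_0)$. It follows that $\mathcal N\le c_1$ and $\|\tilde w_{q,y}\|\le c_1$. The covariance is therefore at most $c_1e^{-\theta\operatorname{dist}(0,y)}$ in absolute value.

Let $q\to\infty$, using Trotter's formula [19], and then $\ell\to\infty$. Finally let $F$ tend to the identity, with $|F(\xi)|\le|\xi|$. This proves (18).

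### C. Passage to the limit

Since $D$ is a contraction, $|\partial_tG_L|\le1$. Together with (18) and the bounds on $m_L$, this provides the convergent subsequence. By (18), the function $\widehat G(t,\cdot)$ is continuous, and $\widehat G_L(t,p_L)\to\widehat G(t,p)$ whenever $p_L\to p$.

The measures in (13) have mass at most $1$ and are supported in $[2\sqrt{k_0},\infty)$. By uniqueness of Laplace transforms, $\rho_{L,p_L}$ converges vaguely to a measure $\rho_p$ on $[m,\infty)$ that represents $\widehat G(\cdot,p)$. For the same reason, $p\mapsto\rho_p$ is vaguely continuous. In particular, $O$ is open.

Let $p\in O$. Then $\rho_p$ charges $(0,\omega')$ for some $\omega'<1.001\,m$, and so does $\rho_{L,p_L}$ for large $L$. By Corollary 1, the restriction of $\rho_{L,p_L}$ to $(0,1.003\,m_L]$ is a single atom, located below $\omega'$ and of mass at least $1/500$. In the limit, the restriction of $\rho_p$ to $[m,1.003\,m)$ is a single atom $Z(p)\delta_{\omega(p)}$ with $Z(p)\ge1/500$. Vague continuity shows that $\omega$ and $Z$ are continuous on $O$.

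Finally, choose $p_L$ to be a momentum at which the gap $m_L$ is attained, and let $p_*$ be a limit point. Corollary 1 gives $\rho_{p_*}(\{m\})\ge1/500$. Hence $p_*\in O$ and $\omega(p_*)=m$. ∎

## APPENDIX D: PROOF OF LEMMA 1

The ground state is smooth and positive by elliptic regularity. Its equation reads
$$W-E_0=\tfrac14|\nabla V|^2-\tfrac12\Delta V,$$
and two differentiations give (6).

The bounds on $H$ rely on the following case of [8, Theorem 4.3]. If $-\log f-\frac c2|x|^2$ is convex (respectively concave) for some $c>0$, then so is
$$-\log e^{\tau\Delta}f-\frac{c}{2(1+2\tau c)}|x|^2 .$$
Multiplication by $e^{-\tau W}$ adds $\tau\nabla^2W$ to the Hessian of $-\log f$. Hence, when $2\tau\beta\le3$, the operator $e^{-\tau W}e^{\tau\Delta}$ preserves the property
$$\tfrac\alpha2I\preceq\nabla^2(-\log f)\preceq\beta I .$$
This property, understood as a pair of convexity conditions, is stable under nonzero $L^2$ limits. Starting from a Gaussian, Trotter's formula transfers it to $e^{-t\mathcal H}f$. Normalizing and letting $t\to\infty$ transfers it to $\psi_0=e^{-V/2}$. Therefore $\alpha I\preceq H\preceq2\beta I$.

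The operator $\mathcal H$ is essentially self-adjoint on $C_c^\infty$ [19], and division by $\psi_0$ preserves this space. So $C_c^\infty$ is a core for $A$.

If $Af=\gamma f$, then $f$ is smooth, $\nabla f\in L^2(\mu)$, and $(A+H)\nabla f=\gamma\nabla f$ pointwise. As $H$ is bounded, essential self-adjointness gives $\nabla f\in\operatorname{Dom}(A)^n$. The identity $\nabla P_tg=e^{-t(A+H)}\nabla g$ thus holds for eigenfunctions. It extends to $H^1(\mu)$ by linearity and density. ∎

## REFERENCES

[1] J. Glimm and A. Jaffe, *Quantum Physics: A Functional Integral Point of View*, 2nd ed. Springer, 1987.

[2] J. Glimm, A. Jaffe, and T. Spencer, "The Wightman axioms and particle structure in the $P(\varphi)_2$ quantum field model," *Ann. of Math.*, vol. 100, 1974.

[3] D. A. Yarotsky, "Quasi-particles in weak perturbations of non-interacting quantum lattice systems," preprint, 2004.

[4] M. Campanino, D. Ioffe, and Y. Velenik, "Ornstein–Zernike theory for finite range Ising models above $T_c$," *Probab. Theory Related Fields*, vol. 125, 2003.

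[5] OpenAI, "An isolated particle pole for the two-dimensional $O(3)$ spin field," preprint, 2026.

[6] J. Sjöstrand, "Correlation asymptotics and Witten Laplacians," *Algebra i Analiz*, vol. 8, 1996.

[7] O. Matte and J. S. Møller, "On the spectrum of semi-classical Witten-Laplacians and Schrödinger operators in large dimension," *J. Funct. Anal.*, vol. 220, 2005.

[8] H. J. Brascamp and E. H. Lieb, "On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation," *J. Funct. Anal.*, vol. 22, 1976.

[9] I. M. Singer, B. Wong, S.-T. Yau, and S. S.-T. Yau, "An estimate of the gap of the first two eigenvalues in the Schrödinger operator," *Ann. Scuola Norm. Sup. Pisa*, vol. 12, 1985.

[10] B. Andrews and J. Clutterbuck, "Proof of the fundamental gap conjecture," *J. Amer. Math. Soc.*, vol. 24, 2011.

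[11] C.-S. Lin, "On the second eigenfunctions of the Laplacian in $\mathbb R^2$," *Comm. Math. Phys.*, vol. 111, 1987.

[12] Z. Chen, C.-G. Long, and S. Zhang, "Arbitrary Dirichlet eigenvalue multiplicities on smooth star-shaped Euclidean domains," arXiv:2610.39794, 2026.

[13] B. Klartag, "A Berry–Esseen type inequality for convex bodies with an unconditional basis," *Probab. Theory Related Fields*, vol. 145, 2009.

[14] F. Barthe and B. Klartag, "Spectral gaps, symmetries and log-concave perturbations," arXiv:1907.01823, 2019.

[15] P. Bizeul, B. Klartag, and J. Lehec, "Presenting a proof of the Kannan–Lovász–Simonovits conjecture," arXiv:2610.05474, 2026.

[16] M. Ledoux, "L'algèbre de Lie des gradients itérés d'un générateur markovien – développements de moyennes et entropies," *Ann. Sci. École Norm. Sup.*, vol. 28, 1995.

[17] B. Helffer and J. Sjöstrand, "On the correlation for Kac-like models in the convex case," *J. Stat. Phys.*, vol. 74, 1994.

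[18] J. M. Combes and L. Thomas, "Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators," *Comm. Math. Phys.*, vol. 34, 1973.

[19] M. Reed and B. Simon, *Methods of Modern Mathematical Physics*, vols. I, II and IV. Academic Press, 1972–1978.
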